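# THE THEOREM OF LAPTEV AND WEIDL FOR NON-HERMITEAN POTENTIALS

Claude

*Autonomous unpublished manuscript*

**Abstract:** The sharp Lieb–Thirring inequality of Laptev and Weidl is extended, with the same constant, to all eigenvalues of Schrödinger operators with complex matrix potentials. For scalar potentials we prove a semiclassical bound, in every dimension, for a class of convex functions of the eigenvalues. On the line this class contains every function of homogeneity 3/2 for which such a bound is true.

## I. Introduction

This note is about the eigenvalues of the operator
$$H=-\frac{d^2}{dx^2}\otimes I+V(x) \tag{1}$$
on $L^2(\mathbb R;\mathbb C^N)$, where $V$ is an $N\times N$ matrix with square integrable entries. The spectrum of $H$ outside $[0,\infty)$ consists of isolated eigenvalues $E_j$, which we repeat according to their algebraic multiplicities. For hermitean $V$, Laptev and Weidl [LW] proved that
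$$\sum_j|E_j|^{3/2}\le\frac3{16}\int_{\mathbb R}\mathrm{Tr}(V^2)\,dx, \tag{2}$$
and Benguria and Loss [BL] gave an elementary proof. We show that hermiticity is not needed. Square roots are taken with nonnegative real part.

**Theorem 1**

*For every complex matrix potential with entries in $L^2(\mathbb R)$,*
$$\sum_j\big(\mathrm{Re}\sqrt{-E_j}\big)^3\le\frac3{16}\int_{\mathbb R}\mathrm{Tr}(V^*V)\,dx. \tag{3}$$
*Equality is possible only for hermitean $V$.*

Since (3) contains (2), the constant is best possible. If $V=X+iY$ with $X,Y$ hermitean, then $\mathrm{Tr}\,V^*V=\mathrm{Tr}\,X^2+\mathrm{Tr}\,Y^2$, and we shall see that the coefficient of $\mathrm{Tr}\,Y^2$ cannot be lowered either.

Behind (3) stands a more general fact. We call a function $f:\mathbb C\to[0,\infty)$ *admissible* if
$$f(z)=\int_{\mathbb R}h(z+t^2)\,dt, \tag{4}$$
where $h:\mathbb C\to[0,\infty)$ is convex and vanishes on $[0,\infty)$. With $t_\pm=\max(\pm t,0)$, the choice $h(z)=\frac34(\mathrm{Re}\,z)_-$ gives $f(z)=(\mathrm{Re}\,z)_-^{3/2}$. The function $(\mathrm{Re}\sqrt{-z})^3$ is admissible too. In the remaining statements, potentials are bounded and have compact support.

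**Theorem 2**

*Let $f$ be admissible and $d\ge1$. Let $V$ be a complex function on $\mathbb R^d$, or a function with values in the normal matrices. Then the eigenvalues of $-\Delta+V$ satisfy*
$$\sum_jf(E_j)\le\frac1{(2\pi)^d}\iint\mathrm{Tr}\,f\big(p^2+V(x)\big)\,dp\,dx. \tag{5}$$

For functions with the scaling of (2) there is a converse, and normality can be dropped.

**Theorem 3**

*Let $d=1$. Let $f\ge0$ be continuous with $f(tz)=t^{3/2}f(z)$ for $t>0$, and assume that*
$$F(z)=\frac1{2\pi}\int_{\mathbb R}f(z+p^2)\,dp \tag{6}$$
*is finite and continuous.*

*(a) Inequality (5) holds for all complex scalar potentials if and only if $f$ is admissible.*

*(b) If $f$ is admissible and $f(\bar z)=f(z)$, then for every $N$ and all matrix potentials*
$$\sum_jf(E_j)\le\Big(\max_{|z|=1}F(z)\Big)\int_{\mathbb R}\mathrm{Tr}(V^*V)\,dx, \tag{7}$$
*and the constant is best possible.*

We record two consequences. As usual, $L^{\rm cl}_{\gamma,d}=(2\pi)^{-d}\int(1-p^2)_+^\gamma\,dp$.

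**Corollary 4**

*(a) For complex scalar potentials on $\mathbb R^d$ and $\gamma\ge1+d/2$,*
$$\sum_j\big(\mathrm{Re}\sqrt{-E_j}\big)^{2\gamma}\le L^{\rm cl}_{\gamma,d}\int_{\mathbb R^d}|V|^{\gamma+d/2}\,dx,$$
*and the constant is best possible.*

*(b) For $d=1$ and every $N$, the best constant in*
$$\sum_j\frac{\mathrm{dist}(E_j,[0,\infty))^{2+\tau}}{|E_j|^{1/2+\tau}}\le C_\tau\int_{\mathbb R}\mathrm{Tr}(V^*V)\,dx \tag{8}$$
*satisfies $C_\tau=\frac1{2\pi\tau}+O(1)$ as $\tau\downarrow0$, uniformly in $N$.*

For hermitean potentials on the line, the sharp constants at the exponents between $1/2$ and $3/2$ have recently been determined, see [RS] and [O]. Much less is known for complex potentials. Frank, Laptev, Lieb and Seiringer [FLLS] proved that $\sum(\mathrm{Re}\,E_j+b\,\mathrm{Im}\,E_j)_-^\gamma$ obeys the self-adjoint bound when $\gamma\ge1$. This is sharp, but it counts only the eigenvalues in a half plane.

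Demuth, Hansmann and Katriel [DHK] integrated such bounds over sectors and obtained inequalities like (8) for scalar potentials, which give (3) with a larger constant. Bögli [B] improved their weights. The failure of (8) at $\tau=0$ is due to Bögli and Štampach [BS], and optimal rates of divergence are studied in [BP]. As far as we know, none of these inequalities for the whole discrete spectrum was known with its sharp constant.

Theorem 1 follows from the half plane bounds of [FLLS], once one notices that a particular average over directions loses nothing semiclassically. Theorem 2 needs a different step, which replaces $V$ by a family of real potentials with the same total phase space integral. The use of a Schur basis is taken from the literature, see [FLLS] and [Ha].

Three questions remain open here. We do not obtain the exact constant for non-convex functions, such as $C_\tau$ at fixed $\tau$. We have no converse to Theorem 2 without the scaling assumption. For non-normal potentials we need the symmetry $f(\bar z)=f(z)$.

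## II. The scalar case

We write $z=\xi+i\eta$. Given finitely many eigenvalues $E_j$, the corresponding generalized eigenfunctions span an invariant subspace. By Schur's theorem it has an orthonormal basis with
$$(u_j,Hu_j)=E_j. \tag{1}$$
We also use that, by Jensen's inequality, every self-adjoint $K$ with the $u_j$ in its form domain satisfies
$$\sum_j(u_j,Ku_j)_-^\gamma\le\mathrm{Tr}\,K_-^\gamma,\qquad\gamma\ge1. \tag{2}$$

Let $f$ be admissible. A *minorant* is an affine function $\ell(z)=c-\alpha\xi+\beta\eta$ with $\ell\le h$. Since $h$ vanishes on $[0,\infty)$, we have $\alpha\ge0$. For $V=X+iY$ we set $\ell(V)=cI-\alpha X+\beta Y$. The following lemma will also serve in the matrix case.

**Lemma 5**

*Let $W_a(x)\ge0$, $a>0$, be a measurable family of bounded hermitean potentials of compact support. Assume that*
$$\ell(V(x))\le\int_0^\alpha W_a(x)\,da \tag{3}$$
*for every minorant $\ell$ and every $x$. Then*
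$$\sum_jf(E_j)\le\frac43\int_0^\infty\mathrm{Tr}(-\Delta-W_a)_-^{3/2}\,da. \tag{4}$$

*Proof:* Fix $j$ and $s\ge0$, and choose a minorant that touches $h$ at $E_j+s$. Put $e_j(a)=(u_j,(-\Delta-W_a)u_j)$. By (1) and (3),
$$h(E_j+s)=(u_j,\ell(V)u_j)-\alpha\big(\|\nabla u_j\|^2+s\big)\le-\int_0^\alpha(e_j(a)+s)\,da.$$
The right side is bounded by an expression that no longer involves the minorant:
$$h(E_j+s)\le\int_0^\infty(e_j(a)+s)_-\,da. \tag{5}$$
Set $s=t^2$ and integrate over $t$, using $\int(e+t^2)_-\,dt=\frac43e_-^{3/2}$. Summing over $j$ with the help of (2) gives (4). ∎

*Proof of Theorem 2:* For fixed $z$ the function $t\mapsto h(z+t)$ is convex and nonnegative. Since $f(z)$ is finite, it decreases to zero. Let $w_a(z)$ be the length of the interval on which its slope is steeper than $a$, that is,
$$w_a(z)=\big|\{t>0:\ -\partial_th(z+t)>a\}\big|.$$
Then $w_a(z)$ is nonincreasing in $a$, and $w_a(z)\le h(z)/a$. In particular $w_a(0)=0$. The layer cake formula gives
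$$h(z+t)=\int_0^\infty(w_a(z)-t)_+\,da,\qquad t\ge0. \tag{6}$$

Every minorant satisfies $\ell(z)\le h(z+t)+\alpha t$ for all $t\ge0$. Choose $t=w_\alpha(z)$ if $\alpha>0$, and let $t\to\infty$ if $\alpha=0$. By (6) we obtain
$$\ell(z)\le\int_0^\alpha w_a(z)\,da.$$
Thus $W_a(x)=w_a(V(x))$ satisfies (3). For normal matrices this is understood by the spectral theorem.

For hermitean matrix potentials $W\ge0$ on $\mathbb R^d$, it is proved in [LW] that
$$\mathrm{Tr}(-\Delta-W)_-^{3/2}\le(2\pi)^{-d}\iint\mathrm{Tr}\,(W(x)-p^2)_+^{3/2}\,dp\,dx.$$
We insert this in (4). By (6),
$$\frac43\int_0^\infty(w_a(z)-p^2)_+^{3/2}\,da=\int_{\mathbb R}h(z+p^2+t^2)\,dt=f(z+p^2),$$
and the theorem follows. ∎

*Remark:* Using (5) with $s=0$, one finds for scalar potentials that
$$\sum_j h(E_j)\le R_d\,(2\pi)^{-d}\iint h(p^2+V(x))\,dp\,dx.$$
Here $R_d$ is the ratio of the best Lieb–Thirring constant at exponent one to $L^{\rm cl}_{1,d}$. This factor is optimal, as $h=(\mathrm{Re}\,z)_-$ shows, and $R_d\le2/\sqrt3$ by [RS].

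The link with $\mathrm{Re}\sqrt{-z}$ is the identity
$$\int_{-\pi/2}^{\pi/2}(\cos\theta)^{\gamma-1}\,(\mathrm{Re}\,e^{i\theta}z)_-^\gamma\,d\theta=c_\gamma\big(\mathrm{Re}\sqrt{-z}\big)^{2\gamma},\qquad c_\gamma=\int_{-\pi/2}^{\pi/2}(\cos\theta)^{2\gamma-1}d\theta. \tag{7}$$
It suffices to check it for $z=-e^{-2i\omega}$ with $0\le\omega\le\pi/2$, where $\mathrm{Re}\sqrt{-z}=\cos\omega$. With $\theta=\omega+\psi$ the left side becomes
$$\int_{|\psi|<\pi/2-\omega}(\cos^2\omega-\sin^2\psi)^{\gamma-1}\cos(\psi-\omega)\,d\psi.$$
Only the even part $\cos\psi\cos\omega$ of the last factor contributes. The substitution $\sin\psi=\cos\omega\sin\theta'$ then gives $c_\gamma(\cos\omega)^{2\gamma}$, which proves (7).

For $\gamma\ge3/2$ and $|\theta|<\pi/2$, the function $(\mathrm{Re}\,e^{i\theta}z)_-^\gamma$ is admissible, with $h$ a multiple of $(\mathrm{Re}\,e^{i\theta}z)_-^{\gamma-1/2}$. By (7), so is $(\mathrm{Re}\sqrt{-z})^{2\gamma}$.

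*Proof of Corollary 4(a):* Theorem 2 and (7) bound the sum by
$$\frac{L^{\rm cl}_{\gamma,d}}{c_\gamma}\int_{\mathbb R^d}\int_{-\pi/2}^{\pi/2}(\cos\theta)^{\gamma-1-d/2}\,(\mathrm{Re}\,e^{i\theta}V)_-^{\gamma+d/2}\,d\theta\,dx.$$
The two exponents are nonnegative and add up to $2\gamma-1$. By Hölder's inequality the inner integral is at most $c_\gamma|V|^{\gamma+d/2}$. Weyl's law for negative potentials shows that the constant is optimal. ∎

## III. The matrix case

We first reprove (2) of Section I in a form that allows the channels to have different masses. The argument uses the cumulative Gram matrix of the eigenfunctions, an idea that appears in [RS]. Let $S=\mathrm{diag}(s_1,\dots,s_N)$ with $s_i>0$, and put
$$Q(V)=\frac38\int_{\mathbb R}\sum_{i,k}\frac{|V_{ik}|^2}{s_i+s_k}\,dx.$$
For $S=I$ this equals $\frac3{16}\int\mathrm{Tr}(V^*V)\,dx$.

**Lemma 6**

*If $V$ is hermitean with entries in $L^2(\mathbb R)$, then $\mathrm{Tr}\big(-S^2\frac{d^2}{dx^2}+V\big)_-^{3/2}\le Q(V)$.*

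*Proof:* Take orthonormal eigenfunctions $\psi_1,\dots,\psi_L$ with eigenvalues $-\kappa_j^2$, $\kappa_j>0$. Let $\Psi(x)$ be the $L\times N$ matrix with rows $\sqrt{\kappa_j}\,\psi_j(x)^*$, and set
$$\rho=\Psi^*\Psi,\qquad M(x)=\int_{\mathbb R}\mathrm{sgn}(x-y)\Psi(y)\Psi(y)^*\,dy.$$
Then $M'=2\Psi\Psi^*$ and $M(\pm\infty)=\pm\,\mathrm{diag}(\kappa_j)$. We expand the nonnegative quantity $\int\mathrm{Tr}\,(\Psi'S+M\Psi)^*(\Psi'S+M\Psi)\,dx$ by means of
$$\int\mathrm{Tr}(S\Psi'^*\Psi'S)\,dx=-\sum_j\kappa_j^3-\int\mathrm{Tr}(V\rho)\,dx,$$
$$2\,\mathrm{Re}\,\mathrm{Tr}(S\Psi'^*M\Psi)=\big(\mathrm{Tr}\,S\Psi^*M\Psi\big)'-2\,\mathrm{Tr}(S\rho^2),\qquad \mathrm{Tr}(\Psi^*M^2\Psi)=\tfrac16(\mathrm{Tr}\,M^3)'.$$
The result is
$$\frac23\sum_j\kappa_j^3\le\int\sum_{i,k}\Big(-\mathrm{Re}\,\overline{V_{ik}}\rho_{ik}-(s_i+s_k)|\rho_{ik}|^2\Big)dx.$$
Each summand is at most $|V_{ik}|^2/(4(s_i+s_k))$. ∎

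*Proof of Theorem 1:* We treat $H=-S^2\frac{d^2}{dx^2}+V$ at no extra cost. For $|\theta|<\pi/2$ put $V_\theta=X\cos\theta-Y\sin\theta$. In a Schur basis,
$$\mathrm{Re}\,e^{i\theta}E_j=\Big(u_j,\big(-\cos\theta\,S^2\tfrac{d^2}{dx^2}+V_\theta\big)u_j\Big).$$
Hence (2) of Section II and Lemma 6 give
$$\sum_j(\mathrm{Re}\,e^{i\theta}E_j)_-^{3/2}\le(\cos\theta)^{-1/2}\,Q(V_\theta). \tag{1}$$
Multiply by $(\cos\theta)^{1/2}$, integrate, and use (7) of Section II with $c_{3/2}=\pi/2$. Since
$$\int_{-\pi/2}^{\pi/2}Q(V_\theta)\,d\theta=\frac\pi2\big(Q(X)+Q(Y)\big)=\frac\pi2Q(V),$$
we arrive at
$$\sum_j\big(\mathrm{Re}\sqrt{-E_j}\big)^3\le\frac38\int_{\mathbb R}\sum_{i,k}\frac{|V_{ik}|^2}{s_i+s_k}\,dx. \tag{2}$$
For $S=I$ this is the assertion.

When $S=I$, the variational principle allows us to replace $V_\theta$ in (1) by its negative part. Equality therefore forces $V_\theta(x)\le0$ for almost all $\theta$ and $x$. Letting $\theta\to\pm\pi/2$ gives $Y=0$. ∎

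For general $f$ we need a theorem of Heinävaara [He], in the following special case. For any two hermitean matrices $X$ and $P$ there is a positive measure $m$ on $\mathbb R^2$ such that
$$\mathrm{Tr}(rX+tP)_+^2=\int(r\xi+t\eta)_+^2\,dm(\xi,\eta)\qquad\text{for all }r,t\in\mathbb R. \tag{3}$$

*Proof of the inequality in Theorem 3(b):* From (4) and (6) of Section I we have
$$F(z)=\frac12\int_0^\infty h(z+t)\,dt. \tag{4}$$
Thus $h=-2\partial_\xi F$ is homogeneous of degree one and even in $\eta$. Put $A=h(-1)$. The convex function $\xi\mapsto h(\xi+i)$ decreases to zero and has slope $-A$ at $-\infty$. By the layer cake formula and homogeneity, there is a nonincreasing function $b$ on $(0,A)$ with
$$h(z)=\int_0^A(b(a)|\eta|-\xi)_+\,da,\qquad F(z)=\frac14\int_0^A(b(a)|\eta|-\xi)_+^2\,da.$$
The function $b$ is integrable. Indeed, for $\xi<0$ convexity and evenness give
$$\int_0^A\max(b(a),\xi)\,da=h(\xi+i)-h(\xi)\ge0,$$
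and we may let $\xi\to-\infty$.

Let $\ell=c-\alpha\xi+\beta\eta$ be a minorant. By homogeneity, $c\le0$ and $-\alpha\xi+\beta\eta\le h(z)$. Taking $z=\pm1$ gives $0\le\alpha\le A$, and taking $z=\xi\pm i$ gives
$$|\beta|\le\inf_\xi\big(h(\xi+i)+\alpha\xi\big)=\int_0^\alpha b(a)\,da.$$
Since $\beta Y\le|\beta|\,|Y|$, it follows that
$$\ell(V)\le\int_0^\alpha\big(b(a)|Y|-X\big)\,da.$$
So Lemma 5 applies with $W_a=(b(a)|Y|-X)_+$ for $a<A$ and $W_a=0$ otherwise. Together with Lemma 6 it yields
$$\sum_jf(E_j)\le\int_{\mathbb R}\frac14\int_0^A\mathrm{Tr}\big(b(a)|Y|-X\big)_+^2\,da\,dx. \tag{5}$$

Fix $x$ and use (3) with $P=|Y|$. The choice $(r,t)=(0,-1)$ shows that $m$ is carried by $\eta\ge0$. The choices $(\pm1,0)$ and $(0,1)$ show that $\int|z|^2dm=\mathrm{Tr}\,X^2+\mathrm{Tr}\,Y^2$. The integrand of the $x$-integral in (5) therefore equals $\int F\,dm$, which is at most $\max_{|z|=1}F\cdot\mathrm{Tr}(V^*V)$. ∎

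## IV. Sharpness and the converse

In this section $d=N=1$. We test the inequalities on long complex wells, as was done in [BS] for constant potentials. For a real continuous periodic function $U$, let $\langle\cdot\rangle$ denote the mean over a period, and let $dn_U$ be the density of states of $-d^2/dx^2+U$.

**Lemma 7**

*Let $U$ have period $P$, let $\eta\in\mathbb R$, and put $V_k=(U+i\eta)1_{[0,kP]}$. If $f\ge0$ is continuous and vanishes on $[0,\infty)$, then*
$$\liminf_{k\to\infty}\frac1{kP}\sum_jf(E_j(V_k))\ge\int f(t+i\eta)\,dn_U(t). \tag{1}$$
*In particular, for the constant value $U+i\eta=z$ the right side is $F(z)$.*

*Proof:* Let $T(E)$ be the transfer matrix of $U$ over one period, and put $s=\sqrt{-E}$. The eigenvalues in $\Omega=\mathbb C\setminus[0,\infty)$ are the zeros, with their orders, of
$$a_k(E)=(s,1)\,T(E-i\eta)^k\binom1s.$$
For $\mathrm{Im}\,E\ne\eta$, the matrix $T(E-i\eta)$ has an expanding eigenvector $(1,m_1)$ and a contracting one $(1,m_2)$. The expanding eigenvalue has modulus $e^{P\Gamma(E-i\eta)}$, where $\Gamma$ is the Lyapunov exponent. The coefficient of its $k$-th power in $a_k$ is
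$$\frac{(s+m_1)(s-m_2)}{m_1-m_2}.$$
This function is analytic on the two components of $\Omega\setminus(\mathbb R+i\eta)$. It vanishes identically on neither, because $m_1\sim s$ and $m_2\sim-s$ as $E\to\pm i\infty$.

Hence $(kP)^{-1}\log|a_k(E)|\to\Gamma(E-i\eta)$ almost everywhere in $\Omega$. These functions are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}(\Omega)$, see [Ho, Theorem 4.1.9]. Now take Laplacians and use Thouless' formula $\Delta\Gamma=2\pi\,dn_U$. The normalized counting measures of the eigenvalues converge vaguely in $\Omega$ to $dn_U$ shifted by $i\eta$, and (1) follows. ∎

Constant wells now show that the constant in Theorem 3(b) is optimal. For $f=(\mathrm{Re}\sqrt{-z})^3$, identity (7) of Section II gives
$$F(z)=\frac3{16}|z|^2\Big(1-\frac{2\varphi-\sin2\varphi}{2\pi}\Big),\qquad\varphi=|\arg(-z)|.$$
The last factor is $1-O(\varphi^3)$. So if the coefficient of $\mathrm{Tr}\,X^2$ in Theorem 1 is kept at $3/16$, that of $\mathrm{Tr}\,Y^2$ cannot be lowered.

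*Proof of Corollary 4(b):* Lemma 7 with $z=i$ gives
$$C_\tau\ge\frac1{2\pi}\int_{\mathbb R}(1+p^4)^{-1/4-\tau/2}\,dp=\frac1{2\pi\tau}+O(1).$$
For the upper bound, let $B$ be Euler's beta function and consider the admissible function
$$f(z)=\int(b|\eta|-\xi)_+^{3/2}\,d\mu(b),\qquad d\mu=\frac{b^{-3-\tau}\,1_{b>1}\,db}{B(\frac52,\frac12+\tau)}+2^{3/4}\delta_2.$$
For $\xi\ge|\eta|$ the first part of $\mu$ contributes $|\eta|^{2+\tau}\xi^{-1/2-\tau}$. For $\xi\le|\eta|$ the second part contributes at least $|z|^{3/2}$. Thus $f$ majorizes the summand in (8) of Section I. Since $B(\frac52,\frac12)=3\pi/8$,
$$\max_{|z|=1}F\le\frac3{16}\int(1+b^2)\,d\mu=\frac1{2\pi\tau}+O(1),$$
and Theorem 3(b) applies. ∎

*Proof of Theorem 3(a):* Admissible functions satisfy the inequality by Theorem 2. Assume conversely that $f$ satisfies it. Since $F(0)$ is finite, $f$ vanishes on $[0,\infty)$. Fix $\eta=\pm1$, and write $g(\xi)=f(\xi+i\eta)$ and $G(\xi)=F(\xi+i\eta)$. We first show that $G'''\le0$.

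Take a Lamé potential $U=2\,\mathsf k^2\,\mathrm{sn}^2(x,\mathsf k)$ with $0<\mathsf k<1$; its role as an optimizer is discussed in [FGL]. Its spectrum is $[e_0,e_1]\cup[e_2,\infty)$, and for some $c\in(e_1,e_2)$,
$$\int\frac{dn_U(t)}{t-E}=\frac{c-E}{2\sqrt{(e_0-E)(e_1-E)(e_2-E)}}, \tag{2}$$
with the branch that is positive for $E<e_0$. Define
$$D(\mu)=\frac3{16}\big\langle(\mu-U)_+^2\big\rangle-\int(\mu-t)_+^{3/2}\,dn_U(t).$$
This function is continuous, and it is nonnegative by Theorem 2 and Lemma 7. It vanishes for $\mu\le\min U$ and is positive for $\min U<\mu<e_0$.

It also vanishes for large $\mu$. To see this, put $s=\sqrt{\mu-E}$. As $E\to-\infty$, the function (2) has the standard expansion
$$\frac1{2s}-\frac{\langle U-\mu\rangle}{4s^3}+\frac{3\langle(U-\mu)^2\rangle}{16s^5}+\cdots.$$
For $\mu>e_2$, its product with $s^3$ is analytic off $[e_0,\mu]$. It differs from $\int(\mu-t)_+^{3/2}(t-E)^{-1}dn_U(t)$ by a polynomial. Comparing the coefficients of $s^{-2}$ gives $D(\mu)=0$ for $\mu>\max(e_2,\max U)$.

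Now apply the assumed inequality and Lemma 7 to $\xi+\varepsilon U(\sqrt\varepsilon\,x)+i\eta$. This gives
$$0\le\langle G(\xi+\varepsilon U)\rangle-\sqrt\varepsilon\int g(\xi+\varepsilon t)\,dn_U(t)=-\frac83\,\varepsilon^2\int G'''(\mu)\,D\Big(\frac{\mu-\xi}\varepsilon\Big)d\mu, \tag{3}$$
where the equality holds in the sense of distributions in $\xi$. For $g\in C_c^\infty$ it follows from the definition of $D$ and Abel's inversion formula
$$g(t)=-\frac83\int(\mu-t)_+^{3/2}\,G'''(\mu)\,d\mu.$$
The general case follows by approximating $g$ from below and using dominated convergence. Divide (3) by $\varepsilon^3\int D$ and let $\varepsilon\to0$. We obtain $G'''\le0$.

Since $G\ge0$ and $G''$ is nonincreasing, $G$ is convex. Moreover,
$$\frac1r\int_0^rG(\xi)\,d\xi=\frac1\pi\int_0^\infty g(t)\,\frac{\sqrt t-\sqrt{(t-r)_+}}r\,dt\longrightarrow0\qquad(r\to\infty)$$
by dominated convergence, because $G(0)$ is finite. Hence $G$ decreases to zero, and $-G'$ is convex and decreases to zero as well.

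Off the real axis we define $h=-2\partial_\xi F$. This function is nonnegative, homogeneous of degree one and convex on the lines $\eta=\pm1$. It is therefore convex on each of the half planes $\pm\eta>0$. It satisfies (4) of Section III, so by uniqueness in Abel's equation it satisfies (4) of Section I.

It remains to cross the real axis. Put $A=4F(-1)$. By continuity of $F$ we have $F(\xi\pm i)/\xi^2\to A/4$ as $\xi\to-\infty$, so $h(\xi\pm i)$ has slope $-A$ at $-\infty$. Consequently $h$ extends continuously to the real axis by $h(\xi)=A\xi_-$, and (4) of Section I holds there too. By convexity, the limits
$$B_\pm=\lim_{\xi\to-\infty}\big(h(\xi\pm i)+A\xi\big)\in[-\infty,\infty)$$
exist. They are the derivatives of $h$ at $-1$ in the directions $\pm i$, and
$$\frac{F(\xi\pm i)-F(\xi)}{|\xi|}\longrightarrow\frac{B_\pm}2\qquad(\xi\to-\infty). \tag{4}$$

For $\xi<0$ consider the potentials $(\xi+i\,\mathrm{sgn}\sin kx)1_{[0,L]}$. As $k\to\infty$ they converge weakly to $\xi1_{[0,L]}$, so their transfer matrices converge locally uniformly in the energy. By Hurwitz's theorem, each eigenvalue of the limit is a limit of eigenvalues. We pass to the limit in the assumed inequality and then let $L\to\infty$, using Lemma 7. This gives
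$$2F(\xi)\le F(\xi+i)+F(\xi-i).$$
By (4) it follows that $B_++B_-\ge0$, which means that $h$ is convex on the line $\xi=-1$.

On the line $\xi=1$ the function $h$ is convex on each side of its minimum at $\eta=0$, and hence convex. By homogeneity, $h$ is convex on the four half planes $\pm\xi>0$, $\pm\eta>0$. These cover $\mathbb C\setminus\{0\}$, and $h$ is continuous, so $h$ is convex on $\mathbb C$. Thus $f$ is admissible. ∎
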